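\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fe}{\mathfrak e}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\sL}{\mathsf L}
\newcommand{\sS}{\mathsf S}
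\newcommand{\sQ}{\mathsf Q}
\newcommand{\sB}{\mathsf B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Wh}{Wh}

\title{Round handles, Whitehead doubles \\ and non-repeating Milnor invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Borromean rings are not topologically round handle slice, which settles the basic case of the round handle problem of Freedman--Krushkal and Kim--Powell--Teichner. We also show that their Whitehead doubles are not boundary slice, even in a rational homology ball. Both statements hold for every link with vanishing linking numbers whose shortest non-zero Milnor invariants include a non-repeating one.

The proof cuts a hypothetical disk exterior along $3$--manifolds and attaches to each cut a lattice over $\overline{\F}_p[[h]]$, built from its Chern--Simons functional. The Milnor invariant forces a supertrace which equals $\pm1$ to be divisible by $h$.
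\end{abstract}
\maketitle

\section*{Introduction}

Let $L=L_1\cup\dots\cup L_m\subset S^3$ be a link with vanishing pairwise linking numbers. For each $i$, attach a \emph{round handle} $S^1\times D^2\times[0,1]$ to $B^4$ along a meridian and a $0$-framed parallel of $L_i$. The two attaching circles are $0$-framed, and the meridian is small enough not to link the parallel. The link is \emph{round handle slice} if it bounds disjoint locally flat disks in the resulting $4$--manifold. The \emph{round handle problem} \cite{FK,KPT} asks which links have this property. Kim, Powell and Teichner showed that all of them would, if topological surgery and the $s$-cobordism theorem held for free fundamental groups.

We say that $L$ has a \emph{non-repeating leading term} if, for some $q\geq3$, all its Milnor invariants of length $<q$ vanish and some invariant of length $q$ with distinct indices does not. Examples are the Borromean rings, all homotopically essential Brunnian links with at least three components, and all homotopically essential links with vanishing linking numbers and at most four components. In the language of Conant, Schneiderman and Teichner \cite{CST}, the condition holds whenever $L$ bounds a twisted Whitney tower of order $q-2$ whose $1$-repeating intersection invariant is non-zero.

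\begin{ithm}\label{thm:round}
A link with a non-repeating leading term is not round handle slice. In particular, the Borromean rings are not round handle slice.
\end{ithm}

An older test question for surgery concerns the untwisted Whitehead double $\Wh(L)$, formed by doubling every component. We allow either sign at each clasp. Since $\Wh(L)$ is a boundary link, all of its Milnor invariants vanish. An $m$-component link is \emph{boundary slice} in a rational homology ball if it bounds disjoint locally flat disks there, and the group of their exterior has a homomorphism to the free group $F_m$ taking some system of meridians in $S^3$ to a basis. Freely slice links are boundary slice, but in general the kernel of the homomorphism is unrestricted.

\begin{ithm}\label{thm:whitehead}
If some sublink of $L$ has a non-repeating leading term, then $\Wh(L)$ is not boundary slice in any rational homology ball.
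\end{ithm}

Recall that a link is \emph{homotopy ribbon} if it bounds locally flat slice disks for which the link group maps onto the group of the disk exterior.

\begin{icor}\label{cor:ribbon}
For $L$ as in Theorem~\ref{thm:whitehead}, the link $\Wh(L)$ is neither freely slice nor homotopy ribbon.
\end{icor}

By contrast, Freedman and Teichner \cite{FT} proved that $\Wh(L)$ is freely slice when $L$ is homotopically trivial$^+$. In the smooth category, A.~Levine \cite{Le} proved that the all-positive Whitehead double of an iterated Bing double of the Hopf link is not slice. In the topological category, two recent preprints of OpenAI \cite{O1,O2} announce that the disk embedding theorem fails for free groups. That failure does not by itself decide the questions above, whose positive answers were only consequences of disk embedding. In the other direction, Corollary~\ref{cor:ribbon} and \cite[Ch.~12]{FQ} give a proof that topological surgery fails for free groups, with $\Wh$ of the Borromean rings as an explicit example.

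\medskip
\textbf{Closures of links.}
Both theorems are instances of one statement about $3$--manifolds. Let $X$ be the exterior of the union of $L$ with a $0$-framed parallel copy. Its boundary consists of tori $T_i^+$ around $L_i$ and $T_i^-$ around the parallel, with meridians $\mu_i^\pm$ and longitudes $\lambda_i^\pm$. A \emph{closure} of $L$ is a closed oriented $3$--manifold obtained by gluing each $T_i^+$ to $T_i^-$ so that $\lambda_i^+$ and $\lambda_i^-$ meet once.

\begin{ithm}\label{thm:main}
Let $M$ be a closure of an $m$-component link with a non-repeating leading term. There is no compact oriented topological $4$--manifold $W$ with boundary $M$ such that
\begin{enumerate}
\item $W$ has the rational homology of a wedge of $m$ circles, and
\item some homomorphism $\pi_1W\to F_m$ is surjective on $\pi_1M$.
\end{enumerate}
\end{ithm}

Nothing is assumed about the homology of the $F_m$-cover of $W$. This is what the round handle problem requires, since the disks there may be knotted. Two restrictions remain. We do not remove condition~(2), so we do not prove that these Whitehead doubles are not slice. We also do not treat homotopically essential links in which a repeating Milnor invariant is shorter than every non-zero non-repeating one, except by passing to sublinks in Theorem~\ref{thm:whitehead}.

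Cutting $W$ along $3$--manifolds dual to the free generators goes back to Freedman's A--B slice problem \cite{F}. The idea that a tensor obstruction can detect the failure of disk embedding should be credited to \cite{O2}. We use no result of \cite{O1,O2}, but we have not compared the arguments in detail and claim no priority for the general strategy. Regarding the Chern--Simons functional as a function modulo the square of an ideal follows Joyce's d-critical loci \cite{J}, and the use of lattices was suggested by integral TQFT \cite{GM}.

\tableofcontents

\section{Closures}\label{sec:closures}
This section deduces Theorems~\ref{thm:round} and~\ref{thm:whitehead} and Corollary~\ref{cor:ribbon} from Theorem~\ref{thm:main}.

In a closure $M$, write $T_i$ for the image of $T_i^\pm$. The curves $\lambda_i^\pm$ are null-homologous and generate $H_1(T_i)$, so $H_1(M)\cong\Z^m$. Collapsing onto the normal directions of the $T_i$ gives a map from $M$ to a wedge of circles, and hence an epimorphism $\pi_1M\to F_m$. Stallings' theorem \cite{St} says that a homomorphism which is bijective on $H_1$ and surjective on $H_2$ is an isomorphism on all lower central quotients. So every epimorphism $\pi_1M\to F_m$ has the same kernel, namely the intersection of the lower central series.

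\subsection{Round handles}
\begin{proof}[Proof of Theorem~\ref{thm:round}]
Let $R$ be $B^4$ with the round handles attached, and let $W$ be the exterior of slice disks $D_i\subset R$. Then $\partial W$ is obtained from $\partial R$ by integral surgery on $L$. After this surgery the small meridian of $L_i$ is a core of the surgery solid torus, and its $0$-framed longitude is $\mu_i^+$. Removing neighborhoods of the attaching circles therefore leaves $X$. The round handle identifies $\mu_i^+$ with $\pm\lambda_i^-$, so $\partial W$ is a closure of $L$.

We have $\pi_1R=F_m$, and $\pi_1\partial W$ maps onto it. The only homology of $R$ above degree one is $H_2(R)\cong\Z^m$. Its $j$th generator is a surface in $\partial R$ made of an annulus in the $j$th handle, a meridional disk of $L_j$, and a Seifert surface for the parallel. This surface has intersection number $\pm\delta_{ij}$ with $L_i$ in $\partial R$, and hence with $D_i$ in $R$. The homology of $(R,W)$ is $\Z^m$ in degree two, and we have just seen that $H_2(R)\to H_2(R,W)$ is an isomorphism. So $W$ has the homology of a wedge of $m$ circles, contradicting Theorem~\ref{thm:main}.
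\end{proof}

\subsection{Whitehead doubles}
\begin{proof}[Proof of Theorem~\ref{thm:whitehead} and Corollary~\ref{cor:ribbon}]
Sublinks of boundary slice links are boundary slice, so it suffices to show that $0$-surgery on $\Wh(L)$ is a closure of $L$.

The Whitehead link is obtained from the Borromean rings $B_1\cup B_2\cup B_3$ by $\pm1$-surgery on $B_3$. The exterior of $B_2\cup B_3$ in $0$-surgery on $B_1$ is the exterior of two coordinate circles $C_2,C_3$ in the $3$--torus, lying in parallel $2$--tori and isotopic to the meridians of $B_2,B_3$. The surgery on $B_3$ produces the torus bundle whose monodromy is a Dehn twist along $C_3$, with $C_2$ removed from a fiber. Cutting along another fiber gives the product of a pair of pants with the circle $C_2$. In forming the satellite, $C_2$ is glued to the longitude of $L_i$ and one cuff is glued to its meridian. These products and the exterior of $L$ together make up $X$. The longitudes on the two sides of the cut are $C_2$ and $C_2\pm C_3$, which meet once.

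If $W$ is a homotopy ribbon exterior, then $\pi_1M\to\pi_1W$ is onto, and by Stallings' theorem its kernel lies in every term of the lower central series. So $\pi_1M\to F_m$ factors through $\pi_1W$, and the link is boundary slice.
\end{proof}

\section{Cuts}\label{sec:cuts}
From now on we suppose that $W$ is as in Theorem~\ref{thm:main}. This section cuts $W$ open and records what the Milnor invariant says about representations of the pieces. Homology has complex coefficients unless stated otherwise.

\subsection{Choosing the cuts}
Number the components so that the non-zero invariant of length $q$ has indices $1,\dots,q$. By Section~\ref{sec:closures}, the collapse map of $M$ extends over $W$. Topological transversality \cite[\S9.5]{FQ} gives disjoint bicollared connected $3$--manifolds $V_i\subset W$ with $\partial V_i=T_i$. Let $\Gamma\subset M$ be a wedge of $m$ circles, the $i$th of which crosses $T_i$ once and misses the other tori. Then $H_*(W,\Gamma;\Q)=0$.

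If $q\geq4$, put $k=q$ and call $V_1,\dots,V_k$ the \emph{cuts}.

If $q=3$, choose an odd prime $\ell$ with $H_*(W,\Gamma;\F_\ell)=0$, and replace $W$, $M$ and $\Gamma$ by their $\ell$-fold cyclic covers dual to $V_3$. Since $\F_\ell[\Z/\ell]$ is an iterated extension of trivial modules, we still have $H_*(W,\Gamma;\Q)=0$. Now $M$ is a union of $\ell$ copies of $X$, which we call sheets. Put $k=4$, and take as cuts the lifts of $V_1$ and $V_2$ at sheets $0$ and $1$. Rename them $V_1,\dots,V_4$, starting with the lift of $V_1$ at sheet $0$.

In both cases there are $k\geq4$ cuts. For $I\subset\{1,\dots,k\}$, let $W_I\supset M_I\supset\Gamma_I$ be the result of cutting along the $V_i$ with $i\in I$. These spaces are connected, and
\[
\partial W_I=M_I\cup\bigcup_{i\in I}(V_i^+\cup V_i^-).
\]
On $\partial V_i$, let $\alpha_i$ be the longitude coming from the $+$ side and $\beta_i$ the longitude coming from the $-$ side. Their copies on the two sides are written $\alpha_i^\pm$ and $\beta_i^\pm$. We base $V_i$ at its point on $\Gamma$.

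\begin{lem}\label{lem:homology}\
\begin{enumerate}
\item The classes $\beta_i^+,\alpha_i^-$ for $i\in I$ are a basis of $H_1(M_I,\Gamma_I)$, in which $\alpha_i^+=\beta_i^-=0$. The boundary tori of the copies of $X$ span $H_2(M_I,\Gamma_I)$.
\item The difference of the two restrictions $H^d(W_I,\Gamma_I)\to\bigoplus_{i\in I}H^d(V_i)$ is an isomorphism for $d=1,2$. For $d=1$, the kernel of its $j$th component is $H^1(W_{I\setminus j},\Gamma_{I\setminus j})$.
\item One of $\alpha_i,\beta_i$ vanishes in $H_1(V_i)$, and the other does not.
\end{enumerate}
\end{lem}
\begin{proof}
The meridians are a basis of $H_1(X)$, and the tori span $H_2(X)$. At each glued torus the Mayer--Vietoris map takes the two longitudes to the two meridians, up to sign. This gives (1), and (2) is the Mayer--Vietoris sequence for $(W,\Gamma)$.

The kernel of $H_1(\partial V_i)\to H_1(V_i)$ is a line. If it contained neither curve, then $\beta_i$ would be a non-zero multiple of $\alpha_i$ in $H_1(V_i)$. It would then vanish on both sides, contradicting (2).
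\end{proof}

Exchanging the names of the sides if necessary, we assume that $\alpha_i=0$ in $H_1(V_i)$. We orient $V_i$ as $V_i^+\subset\partial W_I$. We orient $\alpha_i$ so that $\int_{\partial V_i}d\theta_\beta\wedge d\theta_\alpha=1$, where $\theta_\alpha,\theta_\beta$ are the angular coordinates along the two curves.

\subsection{Representations near the trivial one}\label{subsec:reps}
Fix an odd integer $n>k$. Let $G=SL_n(\C)$, with Lie algebra $\g$ and trace form $\la\ ,\ \ra$. Note that $\dim\g$ is even. The maximal ideal of any local ring is written $\fm$. The ideal generated by a vector means the ideal generated by its coordinates.

Let $Z$ be a finite connected complex with a connected subgraph $\Gamma$, and let $R$ be a complete Noetherian local $\C$-algebra with residue field $\C$. A \emph{representation over $R$} is a homomorphism $\pi_1(Z/\Gamma)\to\ker(G(R)\to G(\C))$. We use the following standard deformation theory; see \cite{GoM}.

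There is a universal representation over a ring $\C[[H^1(Z,\Gamma)\otimes\g]]/\fr_Z$, where $\fr_Z\subset\fm^2$ and the brackets denote formal functions on the vector space. The obstruction to lifting it modulo $\fm\fr_Z$ lies in $H^2(Z,\Gamma)\otimes\g\otimes\fr_Z/\fm\fr_Z$. Its coefficients span $\fr_Z/\fm\fr_Z$, since otherwise the representation would extend over a larger quotient. Naturality of the obstruction and Nakayama's lemma then give:
\begin{itemize}
\item[($*$)] If maps $Z_j\to Z$ are jointly injective on $H^2$, then $\fr_Z$ is generated by the pullbacks of the $\fr_{Z_j}$, under any lifts of the restriction maps to the power series rings.
\end{itemize}
For a torus, $\fr_Z$ is generated by the commutator of the logarithms of the two holonomies.

\subsection{Signals and longitudes}
Each cut $i\in I$ has two \emph{legs} $i^+$ and $i^-$. Their \emph{signals} are
\[
z_{i^+}=b_i=\log\rho(\beta_i^+),\qquad z_{i^-}=a_i=\log\rho(\alpha_i^-).
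\]
By Lemma~\ref{lem:homology}(1), the universal representation $\rho$ of $M_I$ is defined over $\C[[z]]/\fr_{M_I}$. Choose series $\kappa_i^+(z)$ and $\kappa_i^-(z)$ representing $\log\rho(\alpha_i^+)$ and $\log\rho(\beta_i^-)$.

\begin{lem}\label{lem:longitudes}
We have $\fr_{M_I}\subset(z)^k$ and $\kappa_i^\pm\in(z)^{k-1}$. Suppose $I=\{1,\dots,k\}$, and choose one leg of each of the cuts $2,\dots,k$. Then each of $\kappa_1^\pm$ has a non-zero term which is multilinear in exactly these $k-1$ signals.
\end{lem}
\begin{proof}
In each copy of $X$, let $l_j$ be the sum of the logarithms of $\rho(\mu_j^\pm)$. To first order this is the logarithm of a meridian of $L_j$ in the exterior of $L$. By \cite{Mi}, the logarithms of the longitudes are Lie series in the logarithms of those meridians. They start in degree $q-1$, where the coefficients are the Milnor invariants of length $q$. At a cut torus each meridian agrees to first order with its signal, up to sign. At an uncut torus each meridian is $\pm$ the longitude from the other side, plus a multiple of its own longitude.

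If $q\geq4$, all longitudes and all uncut meridians have order at least $k-1$ in $z$. The leading term of $\kappa_1^\pm$ is a Lie polynomial in the $l_j=\pm b_j\pm a_j$, and its part multilinear in $l_2,\dots,l_k$ is non-zero.

If $q=3$, all longitudes and all uncut meridians have order at least two. The quadratic part of the $j$th longitude involves only brackets $[l_r,l_s]$ with $j,r,s$ distinct. So the first and second longitudes have order at least three on every sheet, as do all longitudes on sheets other than $0$ and $1$. Indicate sheets by superscripts. In degree two, $l_3^{(0)}$ is $\pm\mu_{123}[l_1^{(1)},l_2^{(1)}]$ plus a multiple of $[l_1^{(0)},l_2^{(0)}]$, and the $l_j^{(0)}$ with $j>3$ are multiples of the latter bracket. Hence the part of $\kappa_1^\pm$ in degree three which involves sheet $1$ is
\[
\pm\mu_{123}^2\,\big[l_2^{(0)},[l_1^{(1)},l_2^{(1)}]\big].
\]

A non-zero multilinear Lie polynomial of degree $k-1$ does not vanish on $\g$: substitute the matrix units $E_{12},\dots,E_{k-1,k}$ in a suitable order. Finally, in both cases the commutator at every torus has order at least $k$. So $\fr_{M_I}\subset(z)^k$ by ($*$).
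\end{proof}

\section{Chern--Simons potentials}\label{sec:potentials}
This section attaches a function to each piece of $\partial W_I$, and shows that their sum vanishes to second order on representations of $W_I$.

\subsection{The potentials of the pieces}
A connection over $R$ on a smooth manifold means a $1$-form $A$ with values in $\g\otimes\fm$, understood modulo each power of $\fm$. Every representation is the holonomy of a flat connection, unique up to based gauge equivalence. Near a boundary torus we always put $A$ in the constant form $a\,d\theta_\alpha+b\,d\theta_\beta$, with holonomies $e^a$ and $e^b$. On an oriented $3$--manifold set
\[
\cs(A)=\int\tfrac12\la A\wedge dA\ra+\tfrac16\la A\wedge[A\wedge A]\ra .
\]
This is unchanged by gauge transformations which are trivial near the boundary. Its variation is
\begin{equation}\label{eq:var}
\delta\cs=\int\la\delta A\wedge F_A\ra+\tfrac12\sum\pm\big(\la a,\delta b\ra-\la b,\delta a\ra\big).
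\end{equation}
The sum is over the boundary tori, and the sign is that of $\int d\theta_\beta\wedge d\theta_\alpha$. For a finite change of $A$ with coefficients in an ideal $K$, the same formula holds modulo $K^2$.

Let $V$ be a cut. Extend $\beta$ to a basis of $H_1(V)$ by loops $\gamma_r$. On $H^1(V)\otimes\g=\g\oplus Y^\circ$ use coordinates $x=(b,y)$, where $b=\log\rho(\beta)$ and $y$ consists of the trace-free parts of the $\rho(\gamma_r)$. Lift the universal flat connection to a connection $A$ over $\C[[x]]$ with boundary value $\mathbf a(x)\,d\theta_\alpha+b\,d\theta_\beta$. Then $\mathbf a\in\fm^2$, because $\alpha$ is null-homologous in $V$. Define
\[
\Phi^\circ=\cs(A)+\tfrac12\la\mathbf a,b\ra,\qquad\text{so that}\qquad
\delta\Phi^\circ=\int\la\delta A\wedge F_A\ra+\la\mathbf a,\delta b\ra .
\]
The second formula shows that $\Phi^\circ$ is independent of choices modulo $\fr_V^2$. In particular it is $G$-invariant modulo $\fr_V^2$.

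\begin{lem}\label{lem:critical}
We have $\partial_b\Phi^\circ\equiv\mathbf a$ modulo $\fr_V$, and $\partial_y\Phi^\circ$ generates $\fr_V$. In particular $\Phi^\circ\in\fm^3$.
\end{lem}
\begin{proof}
The curvature has coefficients in $\fr_V$, which gives the congruence and shows that $\partial_y\Phi^\circ\in\fr_V$. Modulo $\fm\fr_V$ the curvature is a closed form representing the obstruction class. Modulo $\fm$ the forms $\partial_yA$ are closed, vanish near $\partial V$, and span $H^1(V,\partial V)\otimes\g$. By Poincar\'e duality, the derivatives $\partial_y\Phi^\circ$ span all the coefficients of the obstruction class.
\end{proof}

Similarly, lift the universal flat connection of $M_I$ to a connection $A$ over $\C[[z]]$, with boundary values given by $z$ and the $\kappa_i^\pm$. Put
\[
\sigma_I=\cs(A)-\tfrac12\sum_{i\in I}\big(\la\kappa_i^+,b_i\ra+\la a_i,\kappa_i^-\ra\big).
\]
By \eqref{eq:var}, $d\sigma_I\equiv-\sum\big(\la\kappa_i^+,db_i\ra+\la\kappa_i^-,da_i\ra\big)$ modulo $\fr_{M_I}$. So Lemma~\ref{lem:longitudes} gives:

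\begin{lem}\label{lem:sigma}
We have $\sigma_I\in(z)^k$. For $I=\{1,\dots,k\}$ and any choice of one leg of each cut, $\sigma_I$ has a non-zero term which is multilinear in exactly these $k$ signals.\hfill$\square$
\end{lem}

\subsection{Gluing}
\begin{lem}\label{lem:stokes}
Let $K\subset\fm$ be an ideal of $R$. Let $x_i=(b_i,y_i)$, $x_i'=(b_i',y_i')$ and $a_i$ have coordinates in $\fm$. Suppose that modulo $K$ the points $x_i$, $x_i'$ and $z=(b,a)$ are the restrictions to $V_i^+$, $V_i^-$ and $M_I$ of a representation of $W_I$. Then
\[
\sum_{i\in I}\big(\Phi_i^\circ(x_i)-\Phi_i^\circ(x_i')+\la a_i,b_i'\ra\big)+\sigma_I(z)\ \in\ K^2 .
\]
\end{lem}
\begin{proof}
Pull back the chosen connections to $R$. They are flat and agree on the tori modulo $K$. Change those on $V_i^\pm$ by forms with coefficients in $K$, so that they agree exactly with the connection on $M_I$. By \eqref{eq:var}, the contributions of $V_i^+$ and $V_i^-$ to $\cs$ become, modulo $K^2$,
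\[
\Phi_i^\circ(x_i)-\tfrac12\la\kappa_i^+,b_i\ra
\qquad\text{and}\qquad
-\Phi_i^\circ(x_i')-\la a_i,\kappa_i^--b_i'\ra+\tfrac12\la a_i,\kappa_i^-\ra .
\]
So the expression in the lemma is congruent to $\cs$ of the glued connection on $\partial W_I$.

Since $\Omega_3^{SO}(W_I)=H_3(W_I;\Z)$, the inclusion of $\partial W_I$ extends to a map $Z\to W_I$ from a \emph{smooth} oriented $4$--manifold. Pulling back the representation, we extend the connection over $Z$ so that it is flat modulo $K$. By Stokes' theorem, $\cs=\frac12\int_Z\la F\wedge F\ra\in K^2$.
\end{proof}

\subsection{Algebraic potentials}
In order to reduce modulo a prime we need algebraic power series. The function $\Phi^\circ$ need not be algebraic, but it becomes so when the boundary holonomy is truncated.

\begin{lem}\label{lem:algebraic}
There is a $G$-invariant algebraic power series $\phi$ with $\phi\equiv\Phi^\circ$ modulo $\fr_V^2+(b,\mathbf a)^{2k}$.
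\end{lem}
\begin{proof}
Let $D\subset\hat D=\C[[x]]$ be the ring of algebraic series, which is the henselization of $\C[x]$ at the origin. Take the henselization of the scheme $\Hom(\pi_1V,G)$ at the trivial representation, and divide by the $2k$th power of the ideal generated by $\rho(\alpha)-1$ and $\rho(\beta)-1$. The coordinates $b,y$ are defined in this ring and generate its maximal ideal. So the ring is a quotient $D/K$, and $K\hat D=\fr_V+(b,\mathbf a)^{2k}$. We first show that $\Phi^\circ\in D+K^2\hat D$.

Fix a large integer $N$. The flat $G$-bundle over $C^\infty(V)\otimes_\C D/K$ lifts to a $G$-bundle with a connection $\nabla$ over $C^\infty(V)\otimes_\C D/K^N$, since bundles lift along nilpotent ideals. We may keep it trivialized near $\partial V$, with $\nabla$ in constant form and $d\theta_\beta$-coefficient $b$. After completion the trivialization extends over $V$, giving a connection form $A'\equiv A$ modulo $K$. Let $f\in\hat D$ represent $\cs(A')+\frac12\la\mathbf a',b\ra$ modulo $K^N$. Then $f\equiv\Phi^\circ$ modulo $K^2$.

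For each coordinate vector field $\partial$, choose a covariant derivative $\nabla_\partial$ on the uncompleted bundle, with values modulo $K^{N-1}$ and equal to $\partial$ near $\partial V$. In the completed trivialization it is $\partial+\chi$, and $[\nabla_\partial,\nabla]=\partial A'-d_{A'}\chi$. The Bianchi identity and \eqref{eq:var} give
\[
\partial f\equiv\int_V\la[\nabla_\partial,\nabla]\wedge F_\nabla\ra+\la\mathbf a',\partial b\ra \pmod{K^{N-1}} .
\]
The right side is defined before completion. So $\partial f\in D+K^{N-1}\hat D$.

Let $\fp$ be an associated prime of $D/K^2$. The ideal $\fp\hat D$ is radical and contains all the $\partial f$. Since $f(0)=0$ and the characteristic is zero, it contains $f$. Choose a derivation $\mathcal D$ of the regular ring $D_\fp$, with coefficients in $\fp D_\fp$, which fixes a regular system of parameters. After localizing at $\fp$, it acts as multiplication by $r$ on $\fp^r\hat D/\fp^{r+1}\hat D$. Hence
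\[
\prod_{r=1}^{N-1}(1-\mathcal D/r)\,f\in\fp^N\hat D_\fp .
\]
Modulo $\fp^N$ this expresses $f$ as a polynomial in $\mathcal D$ applied to $\mathcal Df$, and $\mathcal Df\in D_\fp+\fp^N\hat D_\fp$. For large $N$ it follows that $f\in D_\fp+K^2\hat D_\fp$ when $\fp$ is a minimal prime. For an arbitrary associated prime it follows that $f\in D_\fp+\mathfrak q\hat D_\fp$, where $\mathfrak q$ is the $\fp$-primary ideal in a fixed primary decomposition of $K^2$. Now $D/K^2$ embeds in the product of the rings $D_\fp/\mathfrak qD_\fp$, and $\hat D/D$ is flat over $D$. Therefore $f\in D+K^2\hat D$.

Let $f_1\in D$ be congruent to $\Phi^\circ$ modulo $K^2$, and let $s_j(x)$ be homogeneous generators of the $G$-invariant polynomials. Averaging $\Phi^\circ$ over $G$ gives a formal series $g(s)$ with $g(s(x))\equiv f_1$ modulo $K^2$. Equivalently,
\[
g(s)-f_1(x)\in\big(s_j-s_j(x)\big)+K^2\quad\text{in }\C[[s,x]].
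\]
Popescu's nested approximation theorem \cite{P} says that if a polynomial system with algebraic coefficients has a formal solution in which one unknown depends only on $s$, then it has an algebraic solution with the same property. So $g$ can be chosen algebraic, and we take $\phi=g(s(x))$.
\end{proof}

\section{Exact equations}\label{sec:exact}
This section turns the congruence of Lemma~\ref{lem:stokes} into equalities between algebraic series, provided that not too many signals are non-zero.

\subsection{Lagrange multipliers}
Enlarge $Y_i^\circ$ to the $G$-module $Y_i=Y_i^\circ\oplus\g^{\otimes2}\oplus\g^{\otimes2}$, with new coordinates $v$ and $w$. On $U_i=\g\oplus Y_i$ define the invariant algebraic series
\[
\Phi_i=\phi_i+\la v,b\otimes b\ra+\la w,\partial_b\phi_i\otimes\partial_b\phi_i\ra\ \in\fm^3 .
\]
From now on $x=(b,y)$ denotes a point of $U_i$, with $y=(y^\circ,v,w)$.

Let $E_I$ be the direct sum of $H^1(W_I,\Gamma_I)\otimes\g$ and a space with coordinates $v_i',w_i$ for $i\in I$. Restriction to $V_i^+$ and $V_i^-$, together with $v_i=0$ and $w_i'=0$, defines linear maps $x_i,x_i'\colon E_I\to U_i$. By Lemma~\ref{lem:homology}:
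\begin{equation}\label{eq:linear}
b_i'=0,\qquad (x_i-x_i')_{i\in I}\colon E_I\xrightarrow{\ \cong\ }\bigoplus_{i\in I}U_i,\qquad E_{I\setminus j}=\{x_j=x_j'\}\subset E_I .
\end{equation}
So the $b_i$ and the differences $y_i-y_i'$ are coordinates on $E_I$.

\subsection{Open and closed legs}
Choose a set $A$ of legs of the cuts in $I$. Call them \emph{open}, and call the other legs \emph{closed}. The signals of closed legs are set to zero. In particular, let $E_A\subset E_I$ be the subspace on which $b_i=0$ whenever $i^+$ is closed.

A monomial in the open signals is \emph{repeating} if it has degree at least two in some signal $z_e$. Let $\sigma_A$ be the sum of the non-repeating terms of $\sigma_I$ in the open signals. Let $z^\gamma$ run through the repeating monomials of degree $k$, and introduce a parameter $t_\gamma$ for each.

\begin{prop}\label{prop:exact}\
\begin{enumerate}
\item If $|A|<k$, there are algebraic germs $x_i,x_i'\colon E_A\to U_i$ such that $b_i'=0$ whenever $i^-$ is open, and
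\[
\sum_{i\in I}\big(\Phi_i(x_i)-\Phi_i(x_i')\big)=0 .
\]
\item If $|A|=k+1$, there are algebraic germs $x_i,x_i'$, depending on a point of $E_A$, on the open signals $a_i$ and on $t$, such that
\[
\sum_{i\in I}\big(\Phi_i(x_i)-\Phi_i(x_i')+\la a_i,b_i'\ra\big)+\sigma_A(z)+\sum_\gamma t_\gamma z^\gamma=0 .
\]
\end{enumerate}
In both cases $b_i$ is the linear coordinate on $E_A$, the germs vanish at the origin, and their linear parts are the maps in \eqref{eq:linear}, up to terms in $a$.
\end{prop}
\begin{proof}
Let $R$ be the ring of formal series in the stated variables. We find a formal solution by correcting an initial point.

\textbf{The initial point.}
Present the universal ring of $W_I$ so that the coordinate $b_i$ maps to $\log\rho(\beta_i^+)$. Lift the restrictions of $\rho$ to $V_i^\pm$ to points $x_i,x_i'$ over $R$, with the multipliers as in the definition of $E_I$. In case~(1), for each open leg $i^-$, define $a_i\in R$ to be $\partial_b\Phi_i^\circ(x_i')$ at this point.

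Let $\fn\subset R$ be generated by the open signals. Let $J$ be generated by the initial values of
\begin{equation}\label{eq:generators}
\partial_{y^\circ}\Phi_i^\circ(x_i),\qquad \partial_{y^\circ}\Phi_i^\circ(x_i'),\qquad a_i-\partial_b\Phi_i^\circ(x_i').
\end{equation}
Put
\[
K=J+\fn^{k-1},\qquad \fe=JK+\sum_{e\in A}(z_e)^2\,\fn^{k-2}.
\]
Since $k\geq4$, we have $2k-2>|A|$. So every monomial of degree $2k-2$ in the open signals is repeating, and $K^2\subset\fe$.

By Lemma~\ref{lem:critical}, Lemma~\ref{lem:homology}(2) and ($*$), the ideal $J$ contains the image of $\fr_{W_I}$. Hence $(x,x',z)$ comes from a representation of $W_I$ modulo $J$. In particular $\mathbf a(x_i)\equiv\kappa_i^+$ and $b_i'\equiv\kappa_i^-$ modulo $J$, so both lie in $K$. In case~(1) we now replace $b_i'$ by $0$ for each open leg $i^-$, and never change it again.

Call a point \emph{admissible} if it is obtained from the initial point by changing $y^\circ$, $y'^\circ$ and the remaining $b'$ by elements of $K$, and changing $v$ and $w'$ by elements of $\fn^{k-2}$. Let $P$ denote the left side of the equation to be solved.

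\textbf{Two estimates.}
At an admissible point,
\begin{itemize}
\item[(a)] $P\in\fe$, and
\item[(b)] the derivatives of $P$ in $y^\circ$, $y'^\circ$ and the remaining $b'$ are congruent modulo $\fm K$ to the corresponding generators \eqref{eq:generators}, up to sign.
\end{itemize}
For (a), start from Lemma~\ref{lem:stokes}. The ideal $(b,\mathbf a)$ of each cut pulls back into $\fn+K$, and $(\fn+K)^{k-1}\subset K$. So replacing $\Phi^\circ$ by $\phi$ changes the value by an element of $K^2$, and the derivatives by elements of $\fm K$. The terms containing $v'$ and $w$ lie in $K^2$. Those containing $v$ and $w'$ lie in $\fe$, because
\begin{equation}\label{eq:a}
\partial_b\phi_i(x_i')\equiv a_i\pmod{J+\fm K}.
\end{equation}
All repeating terms of $\sigma_I$, and all $z^\gamma$, lie in $\fe$ by Lemma~\ref{lem:sigma}. If $|A|<k$, every term of $\sigma_I$ is repeating. This proves (a).

For (b), the second derivatives of $\Phi^\circ$ lie in $\fm$, so moving the point changes its first derivatives by elements of $\fm K$. The multiplier terms contribute elements of $\fm K$ and of $\fm\,\fn^{k-2}(\fn+K)\subset\fm K$.

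\textbf{The iteration.}
Suppose that $P\in\fm^r\fe$ at an admissible point. Changing $v_i$ by $\nu$ adds $\la\nu,b_i\otimes b_i\ra$ to $P$. By \eqref{eq:a}, changing $w_i'$ by $\nu\in\fm^r\fn^{k-2}$ subtracts $\la\nu,a_i\otimes a_i\ra$, modulo $\fm^rJK+\fm^{r+1}\fe$. So changes in $\fm^r\fn^{k-2}$ arrange that $P\in\fm^rJK+\fm^{r+1}\fe$.

Next, by (b), changing $y^\circ$, $y'^\circ$ and $b'$ by elements of $\fm^rK$ cancels the part in $\fm^rJK$. The second derivatives of $P$ in these variables lie in $\fm$, so the error lies in $\fm^{r+1}K^2$. Now $P\in\fm^{r+1}\fe$.

The iteration converges to a formal solution. Its linear part is as claimed, since $K\subset(a)+\fm^2$ and $\fn^{k-2}\subset\fm^2$. The equation is given by algebraic series, so Artin's approximation theorem \cite{A} provides an algebraic solution congruent to the formal one modulo $\fm^2$.
\end{proof}

\subsection{Reduction modulo $p$}
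There are finitely many choices of $I$ and $A$. Each algebraic series is defined on an \'etale neighborhood over a finitely generated subring of $\C$. So all the series in Proposition~\ref{prop:exact} have their coefficients in one such subring. Enlarge it to contain the inverses of $n!$ and of the non-zero coefficients of the polynomials $\sigma_A$, as well as the entries of an orthonormal basis of $\g$. Then choose a homomorphism from it to $\Bbbk=\overline{\F}_p$.

From now on all data are over $\Bbbk$. The Lie algebra $\g$ is simple, it annihilates each $\Phi_i$, and the equations of Proposition~\ref{prop:exact} still hold. The terms given by Lemma~\ref{lem:sigma} are still non-zero.

\section{Lattices}\label{sec:lattices}
This section converts Proposition~\ref{prop:exact} into integrality statements for linear operators. Put $\cO=\Bbbk[[h]]$ and $\K=\Bbbk((h))$. A \emph{lattice} in a finite-dimensional $\K$-vector space is a finitely generated $\cO$-submodule which spans it.

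\subsection{Truncated differential forms}
For a $\Bbbk$-vector space $Y$ with coordinates $y_j$, let
\[
\mathcal F(Y)=\K[y]/(y_j^p),\qquad \Omega(Y)=\mathcal F(Y)\otimes\Lambda(dy).
\]
A form is \emph{integral} if its coefficients lie in $\cO$. Forms pull back along any formal map which preserves the origin. Write $\int_Y$ for the coefficient of $\prod y_j^{p-1}dy_j$ in a form, or of $\prod y_j^{p-1}$ in a function. It vanishes on exact forms and defines a perfect pairing on integral forms.

The cohomology $H(Y)$ of $\Omega(Y)$ is the exterior algebra on the classes $y_j^{p-1}dy_j$. The class of $f^{p-1}df$ is additive in $f\in\fm$, as one sees by differentiating the polynomial $((f+g)^p-f^p-g^p)/p$. It vanishes on $\fm^2$, because $f^p=0$ for $f\in\fm$. Therefore \emph{the map induced on cohomology by a formal map depends only on its linear part}.

The ideal $\fm$ has divided powers $\gamma_r$, inherited from $\Z_{(p)}[y]/(y_j^p)$. For $f,g\in\fm$ and $r\geq p$ we have $\gamma_r(fg)=f^r\gamma_r(g)=0$. So for any $\Psi=\sum f_jg_j\in\fm^2$,
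\[
e^{\Psi/h}:=\sum_r\gamma_r(\Psi)h^{-r}=\prod_j\ \sum_{r<p}\frac{(f_jg_j/h)^r}{r!}.
\]
The right side shows that this exponential takes sums to products, commutes with pullback, and satisfies $de^{\Psi/h}=e^{\Psi/h}d\Psi/h$.

We also use \emph{relative} forms $\mathcal F(B)\otimes\Omega(Y)$ on $B\oplus Y$, with the differential in the $Y$ directions only. Their cohomology is $\mathcal F(B)\otimes H(Y)$. For a series $\Psi\in\fm^2$ on $B\oplus Y$ with coefficients in $\Bbbk$, define the graded lattice
\[
\sL(\Psi)=\big\{[\omega]\ \big|\ \omega\text{ is closed and }e^{\Psi/h}\omega\text{ is integral}\big\}\subset\mathcal F(B)\otimes H(Y).
\]
The \emph{absolute} case is $B=0$.

\begin{lem}\label{lem:duality}
The lattices $\sL(\Psi)$ and $\sL(-\Psi)$ are dual under $\int_{B\oplus Y}$.
\end{lem}
\begin{proof}
Multiplication by $e^{\Psi/h}$ identifies $\sL(\Psi)$ with the cohomology modulo torsion of the integral forms under the differential $hd-d\Psi\wedge$. This is a finite complex of free $\cO$-modules. Its dual is, up to signs, the same complex with $-\Psi$ in place of $\Psi$. Apply the universal coefficient theorem.
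\end{proof}

\subsection{The lattices of a cut}
Write $H_i=H(Y_i)$ and $\mathcal F=\mathcal F(\g)$. We attach three lattices to the $i$th cut:
\begin{itemize}
\item $\Lambda_i\subset\mathcal F\otimes H_i$ is $\sL(-\Phi_i)$, formed relative to $b$.
\item $\sQ_i\subset H_i$ is the absolute lattice $\sL(-\Phi_i|_{Y_i})$.
\item $\sS_i\subset H_i$ is the restriction to $Y_i$ of the absolute lattice $\sL(-\Phi_i)\subset H(U_i)$.
\end{itemize}
Clearly $\sS_i\subset\sQ_i$. The lattice $\Lambda_i$ is stable under multiplication by $b$ and under $h\partial_b$. Since $\Phi_i$ is invariant, it is also stable under Lie derivatives along $\g$. By Cartan's formula these act trivially on $H_i$. So $\Lambda_i$ is stable under the action of $\g$ on the factor $\mathcal F$ alone.

\subsection{Transfer operators}
Let $E_I^0\subset E_I$ be the subspace on which all $b_i$ vanish. It has coordinates $y-y'$. Define $\Theta_I\in\End\big(\bigotimes_{i\in I}H_i\big)$ by
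\[
\int_{\oplus Y_i}u\wedge\Theta_Iu'=\int_{E_I^0}y^*u\wedge y'^*u' .
\]
This operator depends only on the linear maps in \eqref{eq:linear}. All our lattices are graded, so we may and do replace $\Theta_I$ by its component which preserves the degree in every factor $H_i$. Accordingly, $\End(H_i)$ and its sublattices will consist of degree-preserving maps. Write $\str$ for the alternating sum of the traces on the graded pieces, and $\str_j$ for the partial supertrace over $H_j$.

\begin{lem}\label{lem:trace}
We have $\Theta_\emptyset=1$ and $\str_j\Theta_I=\pm\Theta_{I\setminus j}$.
\end{lem}
\begin{proof}
This is the Lefschetz formula. The dimension of $Y_j$ is even. Taking the supertrace inserts into the integral the signed sum of $y_j^*u\wedge y_j'^*u'$ over dual bases of $H_j$. In the exterior algebra this sum is $\pm$ the product of the classes $f^{p-1}df$, where $f$ runs through the coordinates of $y_j-y_j'$. Inserting that product restricts the integral to $\{y_j=y_j'\}=E_{I\setminus j}^0$.
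\end{proof}

\begin{prop}\label{prop:few}
Suppose $|A|<k$. Then $\Theta_I\in\bigotimes_{i\in I}\Hom(\mathsf D_i,\mathsf C_i)$, where
\[
\mathsf D_i=\begin{cases}\sQ_i& i^-\text{ open},\\ \sS_i& i^-\text{ closed},\end{cases}
\qquad\qquad
\mathsf C_i=\begin{cases}\sS_i& i^+\text{ open},\\ \sQ_i& i^+\text{ closed}.\end{cases}
\]
\end{prop}
\begin{proof}
Use the germs of Proposition~\ref{prop:exact}(1). The germ $x_i$ takes values in $U_i$ if $i^+$ is open, and in $Y_i$ otherwise. The germ $x_i'$ takes values in $Y_i$ if $i^-$ is open, and in $U_i$ otherwise. On these spaces take closed absolute forms $\omega_i$ and $\omega_i'$ such that $e^{\Phi_i/h}\omega_i$ and $e^{-\Phi_i/h}\omega_i'$ are integral. The exponentials cancel after pullback, so
\[
\int_{E_A}\ \bigwedge_i x_i^*\omega_i\wedge x_i'^*\omega_i'\ \in\ \cO .
\]
This number can be computed from the linear parts of the germs. It depends on $\omega_i'$ only through its restriction to $Y_i$, which can be any element of $\mathsf D_i$. If $i^+$ is closed, $[\omega_i]$ can be any element of the dual of $\sQ_i$, by Lemma~\ref{lem:duality}. If $i^+$ is open, $[\omega_i]$ can be $\big(\prod b^{p-1}db\big)\wedge u$ for any $u$ in the dual of $\sS_i$, and the first factor restricts the integral to $b_i=0$. So these numbers are the required matrix coefficients of $\Theta_I$.
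\end{proof}

\subsection{Signal operators}
Now let $I=\{1,\dots,k\}$. Let $A$ consist of both legs of the first cut and one leg of each other cut. A truncated polynomial $f$ in the open signals defines an operator
\[
\hat f\colon\bigotimes_{i^-\text{ open}}\mathcal F\longrightarrow\bigotimes_{i^+\text{ open}}\mathcal F,\qquad
(\hat f\chi)(b)=f(b,\,a=h\partial_{b'})\,\chi(b')\Big|_{b'=0}.
\]
Let $\cI$ be the $\cO$-module of those $f$ for which $\hat f\otimes\Theta_I\in\bigotimes\Hom(\mathsf D_i,\mathsf C_i)$. Here the lattice at an open leg is now $\Lambda_i$, while the lattices at closed legs are as in Proposition~\ref{prop:few}.

Composing on the left and on the right with the operators which preserve $\Lambda_i$ shows that $\cI$ is stable under multiplication by the signals. It also shows that $\cI$ is stable under $\g^A$, one copy of $\g$ acting on each open signal \emph{separately}.

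\begin{prop}\label{prop:many}
Let $z_i$ be any coordinate of an open signal of the $i$th cut. Then $h^{-1}z_1z_2\cdots z_k\in\cI$.
\end{prop}
\begin{proof}
Put $\tau=\sigma_A+\sum t_\gamma z^\gamma$, with $t_\gamma^p=0$. We first show that every coefficient of $e^{-\tau/h}$, as a polynomial in $t$, lies in $\cI$.

At closed legs, choose forms as in the previous proof. At an open leg $i^+$, take a closed relative form $\omega_i$ with $e^{\Phi_i/h}\omega_i$ integral. By Lemma~\ref{lem:duality}, its class can be any element of the dual of $\Lambda_i$. At an open leg $i^-$, take a closed relative form $\chi$ with $e^{-\Phi_i/h}\chi$ integral, and put
\[
\omega_i'=e^{-\la a,b'\ra/h}\prod_j\big(a^{(j)}-h\partial_j\big)^{p-1}\chi ,
\]
where $j$ indexes the coordinates of $\g$ and $\partial_j$ differentiates in $b'$. Since $(a^{(j)}-h\partial_j)^p=0$, this form is independent of $b'$. So it is a closed absolute form on $U_i$, depending on the parameter $a$. The form $e^{(\la a,b'\ra-\Phi_i)/h}\omega_i'$ is integral. Finally, the identity $(s-s')^{p-1}=\sum s^{p-1-r}s'^r$ gives
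\[
\int_a f(a)\,\omega_i'\big|_{b'=0}=f(h\partial_{b'})\chi\big|_{b'=0}.
\]

Pull back all these forms along the germs of Proposition~\ref{prop:exact}(2), as forms relative to $(z,t)$. By the equation in that proposition, their product becomes integral after multiplication by $e^{-\tau/h}$. Integrate first over $E_I^0$, where only the linear parts of the germs matter, and then over $z$. The result is an arbitrary matrix coefficient of $\widehat{e^{-\tau/h}}\otimes\Theta_I$. This proves the claim.

Let $\cB$ be the $\cO$-algebra generated by the signals and the elements $z^\gamma/h$. The claim says that $e^{-\sigma_A/h}$ lies in
\[
\cI_0=\{f\mid\cB f\subset\cI\},
\]
which is a $\cB$-module stable under $\g^A$. Let $\cB_+\subset\cB$ be the nilpotent ideal of elements without constant term.

For each subset $A'\subset A$, the polynomials multilinear in exactly the signals of $A'$ form a simple $\g^A$-module. These modules are pairwise non-isomorphic. Let $\cU$ be the sum of those in which $\sigma_A$ has a non-zero component. Then $1-\sigma_A/h$ generates $\Bbbk\oplus\cU/h$ under $\g^A$.

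Every monomial in $\cU$ involves at least $k$ of the $k+1$ open legs. So two of them share at least $k-1\geq3$ legs, and their product is divisible by some $z^\gamma z^{\gamma'}$. Thus $(\cU/h)^2\subset\cB_+$. For the module $\cE=\cB+\cB\,\cU/h$, we obtain
\[
e^{-\sigma_A/h}\equiv1-\sigma_A/h\pmod{\cB_+\cE}.
\]
It follows that $(\cI_0\cap\cE)+\cB_+\cE=\cE$. Since $\cB_+$ is nilpotent, $\cE\subset\cI_0$. By Lemma~\ref{lem:sigma}, the monomial $z_1\cdots z_k$ lies in $\cU$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
For $1\leq j\leq k$, abbreviate $\Theta_j=\Theta_{\{2,\dots,j\}}$, so that $\Theta_1=1$. We will evaluate a product of linear functionals on $\Theta_k$ in two ways. Modulo $h$, Proposition~\ref{prop:many} will give $0$, and Proposition~\ref{prop:few} will give $\pm1$.

\subsection{Removing the first cut}
Let $b$ and $a$ now denote the first coordinates of the two signals of a cut. The corresponding operators are
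\[
\hat b\chi=b\,\chi(0)\qquad\text{and}\qquad\hat a\chi=h\,\partial_b\chi(0).
\]
Define
\[
\cL_1=\big\{c\in\End(H_1)\ \big|\ (\hat b+\hat a)\otimes c\text{ preserves }\Lambda_1\big\}.
\]
The following observation is where the obstruction comes from.

\begin{lem}\label{lem:rounding}
If $c\in\cL_1$, then $\str c\in\cO$.
\end{lem}
\begin{proof}
The operator $\hat b+\hat a$ takes $1$ to $b$, and $b$ to $h$. So it has $\sqrt h$ as an eigenvalue. The eigenvalues of an operator which preserves a lattice are integral over $\cO$. Hence every eigenvalue of $c$ has $h$-adic valuation at least $-\frac12$, and so does $\str c$. But $\str c$ lies in $\K$, so its valuation is an integer.
\end{proof}

For $i\geq2$, let $\sB_i=\{u\in H_i\mid b\otimes u\in\Lambda_i\}$, and define
\[
\cL_i=\Hom(\sS_i,\sB_i)\cap\Hom(h\sB_i,\sQ_i).
\]

\begin{lem}\label{lem:divisible}
We have $\Theta_k\in h\,\cL_2\otimes\dots\otimes\cL_k$.
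\end{lem}
\begin{proof}
For a non-zero operator $g$, the elements $g\otimes c$ of a lattice form a direct summand of it. So if $(\bigotimes g_i)\otimes\Theta$ lies in a tensor product of lattices, then $\Theta$ lies in the tensor product of the corresponding lattices of elements $c$.

Apply this to $h^{-1}(b_1+a_1)z_2\cdots z_k$, which lies in $\cI$ by Proposition~\ref{prop:many}. For the first cut the resulting lattice is $\cL_1$. If $z_i=b_i$, it is $\Hom(\sS_i,\sB_i)$. If $z_i=a_i$, it is contained in $\Hom(h\sB_i,\sQ_i)$, because $\hat a(b)=h$.

This holds for all $2^{k-1}$ choices of legs. Intersecting one factor at a time gives $\Theta_{\{1,\dots,k\}}\in h\,\cL_1\otimes\dots\otimes\cL_k$. Now take $\str_1$, using Lemmas~\ref{lem:trace} and~\ref{lem:rounding}.
\end{proof}

\subsection{A reduced supertrace}
For $i\geq2$, define lattices $\cN_i\subset\cP_i\subset\cM_i$ by
\[
\cN_i=\Hom(\sQ_i,\sS_i),\qquad \cP_i=\End(\sS_i)\cap\End(\sQ_i),\qquad \cM_i=\Hom(\sS_i,\sQ_i).
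\]
Apply Proposition~\ref{prop:few} with one open leg at each of the cuts $2,\dots,k$, in all possible ways. Apply it again to the cuts $2,\dots,j$, with only the two legs of the $j$th cut open. This gives
\begin{equation}\label{eq:two}
\Theta_k\in\cP_2\otimes\dots\otimes\cP_k
\qquad\text{and}\qquad
\Theta_j\in\cM_2\otimes\dots\otimes\cM_{j-1}\otimes\cN_j .
\end{equation}

The algebra $\cP_i$ acts on the graded $\Bbbk$-vector space $\sS_i/(\sS_i\cap h\sQ_i)$. Let $\vartheta_i\colon\cP_i\to\Bbbk$ be the supertrace of this action.

\begin{lem}\label{lem:reduced}
The functional $\vartheta_i$ agrees with $\str$ modulo $h$ on $\cN_i$. It vanishes on $\cP_i\cap h\cM_i$ and on $\cP_i\cap h\cL_i$.
\end{lem}
\begin{proof}
An element of $\cN_i$ maps $\sS_i\cap h\sQ_i$ into $h\sS_i$. So its supertrace on $\sS_i/h\sS_i$ equals its supertrace on the quotient $\sS_i/(\sS_i\cap h\sQ_i)$. An element of $\cP_i\cap h\cM_i$ acts as zero on this quotient. If $c\in\cP_i\cap h\cL_i$, then $c\,\sS_i\subset h\sB_i$ and $c(h\sB_i)\subset h\sQ_i$. So $c^2$ acts as zero, and $c$ has supertrace zero.
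\end{proof}

By the theory of elementary divisors, $\cP_i$ has a basis $e_r$ such that $\cL_i$ has a basis $h^{d_r}e_r$. Lemma~\ref{lem:reduced} gives $\vartheta_i(e_r)=0$ whenever $d_r<0$. So $\vartheta_i$ lifts to a $\K$-linear functional $\psi_i$ on $\End(H_i)$ which takes values in $\cO$ on both $\cP_i$ and $\cL_i$. In the same way, it lifts to a functional $\psi_i'$ which takes values in $\cO$ on $\cM_i$.

\subsection{The contradiction}
By Lemma~\ref{lem:divisible},
\[
(\psi_2\otimes\dots\otimes\psi_k)(\Theta_k)\equiv0\pmod h.
\]
The functionals $\psi_i$ and $\psi_i'$ agree modulo $h$ on $\cP_i$. So the first inclusion in \eqref{eq:two} gives
\[
(\psi_2'\otimes\dots\otimes\psi_k')(\Theta_k)\equiv0\pmod h.
\]
On the other hand, by the second inclusion in \eqref{eq:two}, applying $\psi_2',\dots,\psi_{j-1}'$ to $\Theta_j$ leaves an element of $\cN_j$. On $\cN_j$, the functional $\psi_j'$ agrees with $\str$ modulo $h$. Hence, by Lemma~\ref{lem:trace},
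\[
(\psi_2'\otimes\dots\otimes\psi_j')(\Theta_j)\equiv\pm(\psi_2'\otimes\dots\otimes\psi_{j-1}')(\Theta_{j-1})\pmod h .
\]
Descending from $j=k$ to $j=2$ gives
\[
(\psi_2'\otimes\dots\otimes\psi_k')(\Theta_k)\equiv\pm\Theta_1=\pm1\pmod h.
\]
This contradiction shows that $W$ does not exist, and proves Theorem~\ref{thm:main}.\hfill$\square$

\end{document}
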